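\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\ff}{\mathbb{F}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\tensor}{\otimes}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[Finite Extensions in Dimension Three]{Finite Extensions Without Small
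Cohen-Macaulay Modules in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 13C14; Secondary 13A35, 13B22, 13D22, 14B05}
\keywords{Absolute integral closure, Cohen-Macaulay modules, Frobenius,
mixed characteristic}

\begin{abstract}
In this article, we determine when the finite stages of the absolute integral
closure $R^+$ carry finitely generated maximal Cohen-Macaulay modules. For a
complete local domain $R$ of residue characteristic $p$, in equal or mixed
characteristic, we prove that they all do if and only if $\dim R\leq 2$. The
essential case is dimension three. There we construct an isolated singularity
over a finite field that has no such module, even after extension of the
residue field. It follows that the known existence theorem for
three-dimensional graded rings extends neither to local rings of dimension
three nor to graded rings of dimension four.
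\end{abstract}

\maketitle

\section{Introduction}

Much of the strength of characteristic $p$ methods comes from the fact that a
ring can be made Cohen-Macaulay by enlarging it. For an excellent local domain
$R$ of characteristic $p$, M.\ Hochster and C.\ Huneke \cite{HH92} proved that
the absolute integral closure $R^+$ is a big Cohen-Macaulay algebra, and
B.\ Bhatt \cite{Bh2} proved an analogue in mixed characteristic. The price is
that $R^+$ is not finitely generated, and one would like to know how much of its
good behavior can be seen at a finite stage. A \textit{small Cohen-Macaulay
module} is a nonzero finitely generated module of depth $\dim R$. Hochster
\cite{Ho} conjectured that every complete local domain has one. In dimension at
most two the normalization will do. In higher dimension one cannot ask for the
module to be an algebra \cite{Bh1}.

The passage to finitely generated objects has worked best in the presence of a
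grading. H.\ Brenner \cite{Br} showed that tight closure is plus closure for
homogeneous ideals in two-dimensional graded domains over $\overline{\ff}_p$.
G.\ Dietz \cite{Di} then removed the grading from the module, in the finite
length case, by extracting a finitely generated graded module from the dual of
$R^{+\mathrm{GR}}$ or $R^\infty$. For a three-dimensional graded domain over a
perfect field of characteristic $p$, a theorem of Hartshorne, Peskine-Szpiro,
and Hochster extracts a small Cohen-Macaulay module from $R^\infty$; see
\cite{ST}. H.\ Schoutens replaced the grading by $F$-purity \cite{Sc1} or by a
suitable derivation \cite{Sc2}. It was natural to hope that, in dimension three
at least, the grading is again only a convenience.

In characteristic zero, graded counterexamples were recently found by
C.\ Anghel \cite{An1}, and local ones were announced by L.\ Chen \cite{Ch} and
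OpenAI \cite{OA}; see the survey \cite{An2}. Anghel and F.\ Chindea \cite{AC}
give examples in mixed characteristic of dimension at least four. The method
behind the local examples in characteristic zero uses Bogomolov's inequality to
bound the length of $H^2_m(M)$ from below by a positive multiple of the rank of
$M$. No such bound can hold for a normal three-dimensional ring of
characteristic $p$ with perfect residue field, since the length of
$H^2_m(R^{1/q})$ does not depend on $q$.

We settle the question for every complete local domain of positive residue
characteristic.
\vspace{3mm}

\noindent
\textbf{Theorem \ref{main}.} \textit{Let $R$ be a complete local domain whose
residue field has characteristic $p>0$. Every module-finite extension domain of
$R$ has a small Cohen-Macaulay module if and only if $\dim R\leq 2$.}
\vspace{3mm}

The ring $R$ may have equal or mixed characteristic, and its residue field is
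arbitrary. Once a finite stage of $R^+$ has no small Cohen-Macaulay module, no
later stage has one. The theorem is deduced from a single three-dimensional
example for each prime.
\vspace{3mm}

\noindent
\textbf{Theorem \ref{example}.} \textit{For every prime $p$ there is a
three-dimensional complete normal local domain $T$ of characteristic $p$, with
finite residue field and regular punctured spectrum, such that no local factor
of $T\widehat{\tensor}_{\ff_p}k$ has a small Cohen-Macaulay module for any
algebraically closed field $k$ of characteristic $p$.}
\vspace{3mm}

The graded theorem works because $F_*\cO$ splits into many pieces on the
punctured spectrum. We arrange for the opposite: $F_*\cO$ is an iterated
extension of copies of $\cO$. The Cohen-Macaulay property is then inherited by
Frobenius pullbacks, as it always is by pullbacks to Galois covers of $p$-power
degree. For a module of rank $r$, a determinant of size $r+1$ shows that certain
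differential operators cannot increase orders of vanishing by too much, when
orders are measured against a system of parameters (Section \ref{obstruction}).
We construct the ring in Section \ref{cusps}. In Section \ref{tower} we violate
this bound in a tower of Artin-Schreier covers. Section \ref{applications}
treats mixed characteristic, general rings, and graded rings.

Several ideas are borrowed. The ring is modeled on the cusps of Hirzebruch and
Tsuchihashi \cite{Ts}, glued formally as in Mumford's construction \cite{Mu}.
The torus is replaced by $\mathbb{G}_a^3$, on which a group of units acts as in
the theory of $t$-modules \cite{Ad}. The obstruction combines a Tate-style trace
estimate \cite{Ta} with the Frobenius proof of the Brian\c{c}on-Skoda Theorem
\cite{HH90}. The passage to mixed characteristic follows Deligne's idea of close
local fields \cite{De}. We do not use the results in characteristic zero.

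\section{Notation and Background}

Throughout, $p$ is a prime, $F$ is the Frobenius morphism, and $B^\infty$ is the
perfect closure of a reduced ring $B$ of characteristic $p$. If a local ring $S$
is a module-finite extension of a regular local ring $A$, then the small
Cohen-Macaulay $S$-modules are the nonzero $S$-modules that are finite and free
over $A$.

\subsection{Unipotent Bundles}

Let $S$ be a three-dimensional complete normal local domain of characteristic
$p$ with perfect residue field, and suppose that its punctured spectrum $V$ is
regular. The small Cohen-Macaulay $S$-modules are exactly the modules
$H^0(V,\cE)$, where $\cE$ is a nonzero vector bundle with $H^1(V,\cE)=0$. A
vector bundle is \textit{unipotent} if it has a finite filtration whose
quotients are isomorphic to $\cO_V$.

\begin{lemma}\label{unip} Let $\cE$ be a vector bundle with $H^1(V,\cE)=0$.
\begin{enumerate}
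\item If $\mathcal N$ is unipotent, then $H^1(V,\cE\tensor\mathcal N)=0$.
\item If $\pi:V'\ra V$ is a composite of finite \'etale Galois covers of
$p$-power degree, then $H^1(V',\pi^*\cE)=0$.
\item If $F_*\cO_V/\cO_V$ is unipotent, then for all $j$ the bundle
$F^j_*\cO_V/\cO_V$ is unipotent and $H^1(V,F^{j*}\cE)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows by induction on the rank. If $\pi$ is finite and $\pi_*\cO$ is
unipotent, then $\pi_*$ preserves unipotent bundles. For a Galois cover with a
$p$-group $G$, the bundle $\pi_*\cO$ is unipotent because $\ff_p[G]$ has trivial
composition factors. The bundle $F^j_*\cO/\cO$ is filtered by the bundles
$F^i_*(F_*\cO/\cO)$. Now use (i) and the projection formula.
\end{proof}

\subsection{Formal Contractions}

We will obtain our rings from formal schemes by a standard argument.

\begin{lemma}\label{contract} Let $k$ be a perfect field of characteristic $p$,
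and let $\fY$ be a Noetherian formal $k$-scheme with an invertible ideal of
definition $\cI$. Suppose that $\fY$ is locally the completion of a normal
threefold along a Cartier divisor with smooth complement. Suppose that
$X=V(\cI)$ is proper over $k$ and that $\cI|_X$ is ample. Then:
\begin{enumerate}
\item $H^1(\fY,\cI^j)=0$ for $j\gg0$.
\item $T=H^0(\fY,\cO)$ is a finite product of three-dimensional complete normal
local domains, and its formation commutes with completed extension of $k$.
\item $\fY$ is the completion along $X$ of a normal projective $T$-scheme $Y$.
The scheme $U=Y\setminus X$ is regular, and it is the complement of the closed
points in $\Spec T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Serre vanishing for the sheaves $\cI^j/\cI^{j+1}$ gives (i). For a suitable
large $j$, we may therefore lift three sections of $\cI^j|_X$ without common
zeros to generators $h_1,h_2,h_3$ of $\cI^j$. They make $\fY$ a proper formal
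scheme over $A=k[[h_1,h_2,h_3]]$. By \cite[5.4.5]{EGA}, it is the completion of a
projective $A$-scheme $Y$.

The induced map from $Y$ to the blowup of the closed point of $\Spec A$ is finite
over the exceptional divisor, by ampleness. It is therefore finite. The local
rings of $Y$ at closed points have the same completions as those of the given
threefolds. By excellence, $Y$ is normal of pure dimension three and $U$ is
regular. Finally, $T=H^0(Y,\cO)$ is finite over $A$, and $U$ is finite over the
punctured spectrum of $A$. This and flat base change give (ii) and (iii).
\end{proof}

We call $U$ the \textit{punctured spectrum} of $\fY$. If $\Spf B$ is an affine
open on which $\cI$ is generated by $\varpi$, we call $B[1/\varpi]$ its
\textit{chart ring}. The ring $B$ is $F$-finite, hence excellent, so
normalization commutes with the completions and restrictions that occur below.

We use Grothendieck's existence theorem \cite[5.1.4]{EGA} in two ways. First, a
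finite morphism to $\fY$ that is \'etale on chart rings gives a finite \'etale
cover of $U$. Second, passing to chart rings is an exact, fully faithful functor
on coherent sheaves on $U$ that commutes with $F_*$. Its image is closed under
taking subsheaves given by compatible submodules on the charts. Thus subbundles
and maps of bundles on $U$ may be defined chart by chart.

\section{An Obstruction Depending on the Rank}
\label{obstruction}

Let $S$ and $V$ be as in Lemma \ref{unip}, with residue field $k$. Fix $r\geq1$
and $q=p^e>r$.

\begin{defn}\label{transl} A \textit{translation structure} on $V$ consists of
$\cO_V^q$-linear operators $D_0=1,D_1,\ldots,D_r$ on $\cO_V$ and
$\cO_V^q$-submodules $0=\cP_{-1}\subseteq\cP_0\subseteq\cdots\subseteq\cP_r$ of
$\cO_V$ such that:
\begin{enumerate}
\item $D_i(fg)=\sum_{a+b=i}D_a(f)D_b(g)$.
\item $D_j$ maps $\cP_j$ onto $\cO_V^q$ with kernel $\cP_{j-1}$, and
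$D_i(\cP_j)=0$ for $i>j$.
\end{enumerate}
\end{defn}

The example to keep in mind comes from a $p$-basis $x_1,x_2,x_3$. There $D_i$ is
the $i$th Hasse derivative with respect to $x_1$, and $\cP_j$ is spanned by
$1,x_1,\ldots,x_1^j$.

\begin{prop}\label{obstr} Suppose that $F_*\cO_V/\cO_V$ is unipotent and that $V$
has a translation structure. Let $h_1,h_2,h_3$ be a system of parameters, and let
$\ord$ be the $m_A$-adic valuation of $A=k[[h_1,h_2,h_3]]$. Suppose that every
extension $v$ of $\ord$ to the fraction field of $S$ satisfies
\begin{equation}\label{gain}
v(D_if)\geq v(f)+4q(r+1)\qquad\text{for all $f$ and all $1\leq i\leq r$.}
\end{equation}
Then $S$ has no small Cohen-Macaulay module of rank $r$.
\end{prop}
\begin{proof}
Suppose that $\cE$ has rank $r$ and $H^1(V,\cE)=0$. By Lemma \ref{unip}, each
$M_j=H^0(V,F^{j*}\cE)$ is a free $A$-module. Fix $s\in M_0$, and write
$s^{p^j}$ for its image in $M_j$. We will show that $s\in m_AM_0$, contradicting
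Nakayama's Lemma.

Since the $D_i$ are $\cO_V^q$-linear, they act on $F^{e*}\cE$ and on $M_e$, and
the product rule continues to hold. As subsheaves of $F^e_*\cO_V$, the $\cP_j$
are unipotent. Lemma \ref{unip}(i) therefore gives elements
$s_0,\ldots,s_r\in M_e$ such that
$$
D_js_j=s^q\qquad\text{and}\qquad D_is_j=0\ \text{ for } i>j.
$$

Let $v$ extend $\ord$, with valuation ring $O_v$, and put $\kappa=4q(r+1)$. The
lattice $\mathcal L=O_vM_e$ in the generic fiber of $F^{e*}\cE$ is free of rank
$r$. By (\ref{gain}) and the product rule, each $D_i$ preserves $\mathcal L$ and
acts linearly on the free $O_v/(h_1^\kappa)$-module
$\mathcal L/h_1^\kappa\mathcal L$. For any linear form $\lambda$ on $\mathcal L$,
the matrix
$$
\bigl(\lambda(D_is_j)\bigr)_{0\leq i,j\leq r}
$$
thus factors, modulo $h_1^\kappa$, through a free module of rank $r$. Its
determinant vanishes modulo $h_1^\kappa$. The matrix is triangular, with
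$\lambda(s^q)$ in every diagonal position, and so $v(\lambda(s^q))\geq 4q$.
Therefore $s^q\in h_1^{4q}O_vM_e$.

Let $O$ be the valuation ring of $\ord$, and let $\widetilde O=\bigcap_vO_v$ be
its integral closure in the fraction field of $S$. We have shown that
$s^q\in h_1^{4q}\widetilde OM_e$. By excellence $\widetilde O$ is finite over
$O$, so $h_1^b\widetilde O\subseteq O\cdot S$ for some $b$. For every
$q'=p^j\geq\max(q,b)$, applying Frobenius gives
$$
s^{q'}\in h_1^{4q'}\widetilde OM_j\subseteq h_1^{3q'}OM_j.
$$
The coordinates of $s^{q'}$ in an $A$-basis of $M_j$ are then elements of $A$ of
order at least $3q'$. Hence $s^{q'}\in(h_1^{q'},h_2^{q'},h_3^{q'})M_j$. In other
words, the image of $s$ in $F^j_*M_j$ lies in $m_AF^j_*M_j$. By Lemma \ref{unip},
the sequence
$$
0\ra M_0\ra F^j_*M_j\ra H^0(V,\cE\tensor(F^j_*\cO_V/\cO_V))\ra0
$$
is exact and its last term is $A$-free. It splits over $A$, and so
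$s\in m_AM_0$.
\end{proof}

\section{Cusps of the Additive Group}
\label{cusps}

In this section, $k$ is any perfect field of characteristic $p$.

\subsection{Units and a Fan}

Let $K=\ff_p((t^{-1}))$, with $|t|=p$, and put
$$
\Lambda=\ff_p[t][\theta]\big/\bigl(\theta(\theta-t)(\theta-t^2)-1\bigr).
$$
The Newton polygon shows that this cubic has three roots in $K$, of degrees $2$,
$1$, and $-3$. Thus $\Lambda\tensor_{\ff_p[t]}K=K^3$, with idempotents
$e_1,e_2,e_3$. The units $\theta$ and $\theta-t$ have degree vectors $(2,1,-3)$
and $(2,-3,1)$. In the group that they generate, choose a subgroup $\Gamma_0$ of
finite index such that each $\gamma\in\Gamma_0$ satisfies
$$
\gamma\equiv1\pmod{t\Lambda}\qquad\text{and}\qquad
\gamma e_i=t^{a_i(\gamma)}(1+\text{lower terms})\,e_i.
$$
The map $a=(a_1,a_2,a_3)$ identifies $\Gamma_0$ with a lattice in the plane
$a_1+a_2+a_3=0$.

Let $\Gamma_0$ act on $\rr^3_{>0}$ by $(\gamma\xi)_i=p^{a_i(\gamma)}\xi_i$. The
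action on rays is cocompact. Define an invariant concave function by
$$
\phi(\xi)=\min_{\gamma\in\Gamma_0}\ \sum_i p^{a_i(\gamma)}\xi_i,
$$
and let $\sigma_\gamma=\gamma^{-1}\sigma_1$ consist of $0$ and the points where
$\gamma$ attains the minimum. Locally, only finitely many $\gamma$ compete. By
the inequality of arithmetic and geometric means, $(1,1,1)$ is interior to
$\sigma_1$. By cocompactness, $\phi$ is at most a constant times
$(\xi_1\xi_2\xi_3)^{1/3}$. Hence there is $c_0>0$ such that
\begin{equation}\label{balanced}
c_0\,\phi(\xi)\leq p^{a_i(\gamma)}\xi_i\leq\phi(\xi)
\qquad\text{for } 0\neq\xi\in\sigma_\gamma.
\end{equation}
The $\sigma_\gamma$ and their faces therefore form a locally finite rational fan
$\Sigma$ on $\rr^3_{>0}$, on which $\phi$ is strictly concave. By
(\ref{balanced}), the differences $a_i(\gamma)-a_i(\gamma')$ are uniformly
bounded when $\sigma_\gamma\cap\sigma_{\gamma'}\neq0$. Fix a subgroup
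$\Gamma\subseteq\Gamma_0$ of finite index such that
\begin{equation}\label{sparse}
\sigma_\gamma\cap\sigma_{\gamma'}=0\qquad
\text{whenever $\gamma\neq\gamma'$ and $\gamma\Gamma=\gamma'\Gamma$.}
\end{equation}

\subsection{Approximate Eigencoordinates}

Let $P=k[x_1,x_2,x_3]$. There is a unique additive map $\lambda\mapsto x_\lambda$
from $\Lambda[1/t]$ to $P^\infty$ with $x_{\theta^{i-1}}=x_i$ and
$x_{t\lambda}=x_\lambda^p$. It sends $\Lambda$ into $P$. The group $\Gamma_0$ acts
on the $k$-algebra $P$ by $\gamma(x_\lambda)=x_{\gamma\lambda}$.

For $\xi\in\rr^3_{>0}$, put $\|\sum c_ie_i\|_\xi=\max_i|c_i|\xi_i$. Let $\tau$ be
a nonzero cone of $\Sigma$. We say that a triple
$\lambda_1,\lambda_2,\lambda_3\in\Lambda[1/t]$ is \textit{adapted} to $\tau$ if
$$
\|\lambda_i-e_i\|_\xi\leq\xi_i/2\qquad\text{for all $i$ and all }0\neq\xi\in\tau.
$$
We then write $y_i=x_{\lambda_i}$, and we let $b\geq0$ be an integer with
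$t^b\lambda_i\in\Lambda$ for all $i$. Since $\Lambda[1/t]$ is dense in $K^3$, any
finite set of cones has a common adapted triple. All absolute values below are
nonarchimedean and trivial on $k$.

\begin{lemma}\label{close} The ring $P$ is finite over
$k[y_1^{p^b},y_2^{p^b},y_3^{p^b}]$. Suppose that $|\cdot|$ is an absolute value
on $P^\infty$ for which $\xi=(\log|y_i|)_i$ is a nonzero point of $\tau$. If
$y_1',y_2',y_3'$ come from a second triple adapted to $\tau$, then
$|y_i'-y_i|\leq|y_i|^{1/2}$.
\end{lemma}
\begin{proof}
The $\lambda_i$ are close to the orthogonal basis $e_i$, so
$\|\sum c_i\lambda_i\|_\xi=\max|c_i|\xi_i$ for $c_i\in K$. In particular, for
each $\lambda\in\Lambda[1/t]$ we can write $c\lambda=\sum c_it^b\lambda_i$ with
$c,c_i\in\ff_p[t]$ and $c\neq0$. As $x_{c\lambda}$ is a nonconstant polynomial in
$x_\lambda$ over $\ff_p$, the first claim follows. Writing
$\log^+=\max(\log,0)$, we also have
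$$
|c|\log^+|x_\lambda|=\log^+|x_{c\lambda}|\leq\max_i|c_it^b|\,\xi_i
=|c|\,\|\lambda\|_\xi.
$$
Take $\lambda=\lambda_i'-\lambda_i$ to obtain the second claim.
\end{proof}

Put $g=(y_1y_2y_3)^{p^b}$, and consider the affine toric variety
$$
W_\tau=\Spec k[\,y^{-m}\,:\,m\in\tau^\vee\cap p^b\zz^3\,].
$$
Its boundary is the zero set of $1/g$. By Lemma \ref{close}, $\Spec P[1/g]$ is
finite over its torus.

Fix an integer $N\geq3$ prime to $p$ and a power $Q>1$ of $p$. Finite \'etale
algebras over a ring correspond to those over its perfect closure. We may thus
define finite \'etale extensions $P[1/g]\subseteq P_1\subseteq P_2$ by adjoining
first the $f_i$ and then the $z_i$, subject to
\begin{equation}\label{covers}
f_i^N=y_i,\qquad z_i^Q-z_i=f_i\qquad(i=1,2,3).
\end{equation}
Concretely, $P_1$ is generated by the $f_i^{p^b}$, and $P_2$ is generated over
$P_1$ by the $z_i^{p^b}$. Normalize $W_\tau$ in $P_1$ and in $P_2$, and complete
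along the inverse image of the boundary. Call the resulting formal schemes
$\fY_\tau$ and $\fZ_\tau$.

Each component of the boundary of one of these normalizations will be called a
\textit{boundary divisor}. It determines an absolute value, unique up to a
power. This absolute value is monomial in the $y_i$, and $\xi=(\log|y_i|)_i$
spans a ray of $\tau$. Note that $\log|z_i|=\xi_i/(NQ)$.

\begin{lemma}\label{indep} Up to canonical isomorphism, $\fY_\tau$ and $\fZ_\tau$
do not depend on the adapted triple. For two triples, at every boundary divisor
we have
\begin{equation}\label{zclose}
|z_i'-z_i|=|f_i'-f_i|\leq e^{-\xi_i/6}.
\end{equation}
\end{lemma}
\begin{proof}
Use the same $b$ for both triples. Let $B$ and $B'$ be the coordinate rings of
the normalizations of the two toric varieties in $P[1/g]$ and $P[1/g']$. The
function $\eta_i=(y_i'/y_i)^{p^b}$ lies in $P[1/g]$. By Lemma \ref{close} and
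normality, it lies in $B$ and equals $1$ along the boundary. With
$\eta=\eta_1\eta_2\eta_3$, the normal ring $B[\eta^{-1}]$ contains the monomials
that define $B'$, and so it contains $B'$. By symmetry, $B[\eta^{-1}]=B'[\eta]$.
Since $g'=\eta g$, the rings $B$ and $B'$ have the same completion.

Over this completion, we identify the covers (\ref{covers}) by
$$
f_i'=f_i\cdot(y_i'/y_i)^{1/N},\qquad z_i'=z_i-\sum_{j\geq0}(f_i'-f_i)^{Q^j}.
$$
The root is given by the binomial series. The second series converges because
$|f_i'-f_i|\leq|y_i|^{1/N-1/2}\leq e^{-\xi_i/6}$ at every boundary divisor. These
are the unique identifications with $|f_i'-f_i|<1$ and $|z_i'-z_i|<1$, so they
are compatible for three triples. They extend to the normalizations.
\end{proof}

A triple adapted to $\tau$ is adapted to the faces of $\tau$, and the faces give
open subsets. We may therefore glue along $\Sigma$, as for toric varieties, to
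obtain formal schemes with a finite map $\widetilde\fZ\ra\widetilde\fY$. Only
$\widetilde\fZ$ depends on $Q$.

\subsection{The Quotient}

Let $(\lambda_i)$ be adapted to $\tau$, and let $\gamma\in\Gamma_0$. Since
$\|\gamma\lambda\|_\xi=\|\lambda\|_{\gamma\xi}$ and
$\|t^{-a_i(\gamma)}\gamma e_i-e_i\|_\xi\leq\xi_i/p$, the triple
$(t^{-a_i(\gamma)}\gamma\lambda_i)$ is adapted to $\gamma^{-1}\tau$. Now fix one
triple adapted to $\sigma_1$, together with its $b$ and $g$. We obtain a triple
adapted to each $\sigma_\gamma$, and we denote the corresponding functions by
$y_{\gamma,i}$, $f_{\gamma,i}$, and $z_{\gamma,i}$. For $\alpha\in\Gamma_0$, we
have $\alpha(y_{\gamma,i})=y_{\alpha\gamma,i}^{p^{a_i(\alpha)}}$. We extend the
action by
\begin{equation}\label{action}
\alpha(f_{\gamma,i})=f_{\alpha\gamma,i}^{p^{a_i(\alpha)}},\qquad
\alpha(z_{\gamma,i})=z_{\alpha\gamma,i}^{p^{a_i(\alpha)}}.
\end{equation}
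The uniqueness in the proof of Lemma \ref{indep} shows that this respects the
gluing. Thus $\Gamma_0$ acts on $\widetilde\fY$ and $\widetilde\fZ$. We refer to
the open set belonging to $\sigma_\gamma$ as \textit{the chart $\gamma$}. Its
chart ring contains $z_{\gamma,i}^{\pm p^j}$, in the case of $\widetilde\fZ$,
whenever $j\geq b+a_i(\gamma)$.

The \textit{level} of a function $f$ at a boundary divisor is
$-\log|f|/\phi(\xi)$. A bound on the level with no divisor specified is meant to
hold at every boundary divisor where $f$ is given. On the chart $\gamma$, the
function $1/\gamma(g)$ has level exactly $p^b$. By normality, these functions
generate an invariant invertible ideal of definition $\cI$, and an element of a
chart ring lies in $\cI^j$ if and only if it has level at least $jp^b$.

\begin{prop}\label{quotient} Let $\Gamma'\subseteq\Gamma$ have finite index. Then
$\widetilde\fY/\Gamma'$ and $\widetilde\fZ/\Gamma'$ satisfy the hypotheses of
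Lemma \ref{contract}. Let $V$ be the punctured spectrum of either one.
\begin{enumerate}
\item The bundle $F_*\cO_V/\cO_V$ is unipotent.
\item Suppose that $\Gamma'\subseteq1+t^e\Lambda$ and $r<q=p^e$. Then the Hasse
derivatives with respect to $x_1$ define a translation structure on $V$.
\end{enumerate}
\end{prop}
\begin{proof}
By (\ref{sparse}), each chart is disjoint from its translates under $\Gamma'$.
The quotient is therefore obtained by gluing finitely many charts, and it has the
required local form.

For a ray $\rho$ of $\Sigma$, let $X_\rho$ be the union of the boundary divisors
over $\rho$. Choose one triple adapted to all the cones that contain $\rho$. We
see that $X_\rho$ is finite over the complete toric surface belonging to $\rho$.
On the chart $\gamma$, the generator $1/\gamma(g)$ is a monomial in this triple
times a function equal to $1$ along the boundary. Hence a power of $\cI$
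restricts on $X_\rho$ to the pullback of the toric line bundle defined by a
multiple of $\phi$. This bundle is ample because $\phi$ is strictly concave. By
(\ref{sparse}), $X_\rho$ is disjoint from its translates, so it embeds as a
closed subscheme of the quotient. Finitely many such subschemes cover the
quotient's boundary. That boundary is therefore proper, and $\cI$ is ample on it.

The algebras $P_1$ and $P_2$ are \'etale over $P$, and $F_*$ commutes with
completion. Thus $x_1,x_2,x_3$ is a $p$-basis of every chart ring. For
$\gamma\in\Gamma_0$, we have $\gamma(x_i)-x_i\in P^p$, since
$\gamma\equiv1\pmod{t\Lambda}$. Filter $F_*\cO$ by the total degree of the basis
monomials in $x_1,x_2,x_3$. This filtration is invariant and begins with $\cO$.
The classes of the monomials give invariant bases of its quotients. This proves
(i).

In (ii), we have $\gamma(x_i)-x_i\in P^q$ for $\gamma\in\Gamma'$. The operator
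$D_i$ is the coefficient of $\epsilon^i$ in the $\cO^q$-algebra map
$\cO\ra\cO[\epsilon]/(\epsilon^q)$ that sends $x_1\mapsto x_1+\epsilon$ and fixes
$x_2$ and $x_3$. This map, and the span $\cP_j$ of $1,x_1,\ldots,x_1^j$ over
$\cO^q$, do not change when the $x_i$ are altered by $q$th powers. They therefore
descend to $V$.
\end{proof}

We put $\fY=\widetilde\fY/\Gamma$ and $T_k=H^0(\fY,\cO)$. Normalization commutes
with extension of the perfect field $\ff_p$, so
$T_k=T_{\ff_p}\widehat\tensor_{\ff_p}k$ by Lemma \ref{contract}.

\section{A Counterexample in Dimension Three}
\label{tower}

Now let $k$ be algebraically closed. Fix $r\geq1$, and fix a power $e$ of $p$ with
$q=p^e>r$. Let $n\geq e$ be a power of $p$, and take $Q=p^n$. Writing $\Gamma^n$
for the group of $n$th powers, put
$$
\fY_n=\widetilde\fY/\Gamma^n,\qquad \fZ_n=\widetilde\fZ/\Gamma^n.
$$
The map $\fY_n\ra\fY$ is \'etale and Galois with group $(\zz/n)^2$. The group
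$G=\ff_Q^3$ acts on $\widetilde\fZ$ by translating the $z_i$. Since $n$ divides
$a_i(\alpha)$ for $\alpha\in\Gamma^n$, this action commutes with that of
$\Gamma^n$, by (\ref{action}). Thus $\fZ_n\ra\fY_n$ is a $G$-torsor on punctured
spectra. Also $\Gamma^n\subseteq\Gamma^e\subseteq1+t^e\Lambda$, so Proposition
\ref{quotient}(ii) applies.

In what follows, $c$ and $C$ denote positive constants that may depend on $r$ but
not on $n$. We will show that $\fZ_n$ has parameters whose level tends to $0$,
while the $D_i$ raise levels by at least $c$. We begin with a vanishing lemma.

\begin{lemma}\label{vanish} There is a constant $C$ with the following property.
Every \v{C}ech $1$-cocycle of functions for the charts of $\fZ_n$ that has level
at least $Cn$ is the coboundary of a cochain of level at least $1$.
\end{lemma}
\begin{proof}
Choose $j_0\geq1$ with $H^1(\fY,\cI^j)=0$ for $j\geq j_0$. The direct image of
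$\cO_{\fY_n}$ is an iterated extension of copies of $\cO_\fY$. Hence
$H^1(\fY_n,\cI^j)=0$ for all $j\geq j_0$ and all $n$. Let $\mathcal A$ be the
direct image of $\cO_{\fZ_n}$ on $\fY_n$.

On the chart $\gamma$, put $Z_i=z_{\gamma,i}^{p^{b+a_i(\gamma)}}$. For
$u\in\ff_Q$, the function $w=\sum_{j<n}(uZ_i)^{p^j}$ lies in
$\cI^{-1}\mathcal A$, by (\ref{balanced}). The group $G$ translates $w$ by a
character $G\ra\ff_p$, and every character of the $i$th factor of $G$ occurs.
Fix a basis $\chi_1,\ldots,\chi_{3n}$ of the characters, each belonging to one
factor. On each chart we obtain $w_1,\ldots,w_{3n}\in\cI^{-1}\mathcal A$ such
that $w_l$ is translated by $\chi_l$. On overlaps, two choices of $w_l$ differ by
a section of $\cI^{-1}\cO_{\fY_n}$. The monomials $w^\nu$ with
$0\leq\nu_l\leq p-1$ form a basis for the extension of chart rings, and
$$
\mathcal V=\bigoplus_\nu\cI^{|\nu|}w^\nu\subseteq\mathcal A
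$$
is a well-defined subsheaf. It is filtered by degree, with quotients that are
sums of sheaves $\cI^j$ with $j\geq 0$. Therefore
$H^1(\fY_n,\cI^{j_0}\mathcal V)=0$.

For an equation $w^p-w=f$, the trace-dual basis to $1,w,\ldots,w^{p-1}$ consists
of polynomials in $w$ over $\ff_p$ of degree at most $p-1$. Put $d=3n(p-1)$.
Taking traces, we see that the coefficients of a section of $\mathcal A$ in the
basis $w^\nu$ lie in $\cI^{-d}$. Hence $\cI^{2d}\mathcal A\subseteq\mathcal V$. A
cocycle with values in $\cI^{j_0+2d}\mathcal A$ is thus the coboundary of a
cochain with values in $\cI^{j_0}\mathcal A$.
\end{proof}

\begin{lemma}\label{small} Put $\ell=\lfloor9n/10\rfloor$ and
$\varepsilon_n=p^{\ell-n}/N$. For large $n$, there are global functions
$h_1,h_2,h_3$ on $\fZ_n$ that generate an invertible ideal whose local generators
have level exactly $\varepsilon_n$.
\end{lemma}
\begin{proof}
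We use truncated Poincar\'e series. For $\beta,\gamma\in\Gamma_0$, consider on the
chart $\gamma$ the monomial
$$
\mu_{\gamma,\beta}=\prod_i z_{\gamma,i}^{-p^{\ell+a_i(\beta)}},\qquad
\text{for which}\quad
\log|\mu_{\gamma,\beta}|=-\varepsilon_n\sum_ip^{a_i(\beta)}\xi_i.
$$
Its level is at least $\varepsilon_n$, with equality exactly when
$\xi\in\sigma_\beta$. Say that $\beta$ is \textit{near} $\gamma$ if
$a_i(\beta)-a_i(\gamma)\geq-\ell/2$ for all $i$. Only finitely many $\beta$ are
near $\gamma$. For these, $\mu_{\gamma,\beta}$ lies in the chart ring as soon as
$\ell\geq2b$. For a coset $\fc\in\Gamma_0/\Gamma$, put
$$
H_{\fc,\gamma}=\sum_{\beta\in\fc,\ \beta\text{ near }\gamma}\mu_{\gamma,\beta}.
$$
By (\ref{action}), $\alpha(\mu_{\gamma,\beta})=\mu_{\alpha\gamma,\alpha\beta}$.
Thus the $H_{\fc,\gamma}$ define a $0$-cochain on $\fZ_n$.

We estimate its coboundary on the overlap of two charts $\gamma$ and $\gamma'$.
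If $\beta$ is near both, then (\ref{zclose}) and (\ref{balanced}) give
$$
\log|\mu_{\gamma',\beta}-\mu_{\gamma,\beta}|
\leq-\tfrac16\min_i p^{\ell+a_i(\beta)}\xi_i
\leq-\tfrac16c_0\,p^{\ell/2}\phi(\xi).
$$
Suppose instead that $\beta$ is near $\gamma$ but not near $\gamma'$. Then
$a_i(\beta)-a_i(\gamma)\leq-\ell/2+C$ for some $i$. The three differences sum to
zero, so $a_j(\beta)-a_j(\gamma)\geq\ell/4-C$ for some $j$. By (\ref{balanced}),
the level of $\mu_{\gamma,\beta}$ is at least $c\,\varepsilon_np^{\ell/4}$. Since
$5\ell/4-n\geq n/8-5/4$, the coboundary has level at least $c\,p^{n/8}$ in all
cases. For large $n$, Lemma \ref{vanish} gives a global function $h_\fc$ such
that $h_\fc-H_{\fc,\gamma}$ has level at least $1$ on every chart $\gamma$.

As $\varepsilon_n<1$, each $h_\fc$ is divisible by $\mu_{\gamma,\gamma}$ on the
chart $\gamma$. Take $\fc=\gamma\Gamma$. By (\ref{sparse}), every term of
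$H_{\fc,\gamma}$ other than $\mu_{\gamma,\gamma}$ has level strictly greater than
$\varepsilon_n$ on this chart. So $h_\fc/\mu_{\gamma,\gamma}$ equals $1$ along
the boundary and is a unit. The $h_\fc$ therefore generate an invertible ideal of
level $\varepsilon_n$. The boundary has dimension two and $k$ is infinite, so
three general linear combinations of the $h_\fc$ generate the same ideal.
\end{proof}

\begin{lemma}\label{contracting} There is a constant $c>0$ such that, at every
boundary divisor of $\fZ_n$,
$$
|D_if|\leq e^{-c\,\phi(\xi)}|f|\qquad(1\leq i\leq r)
$$
for all $f$ in the completed function field $\mathcal K$ of that divisor's
valuation.
\end{lemma}
\begin{proof}
We work on $\widetilde\fZ$. The group $\Gamma^e$ preserves $\phi$ and commutes
with the $D_i$. We may thus assume that the divisor lies in a chart $\gamma$,
where $\gamma$ belongs to a fixed finite set of representatives for
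$\Gamma_0/\Gamma^e$. Let $Y_j,U_j,Z_j$ be the $p^{b+a_j(\gamma)}$th powers of
$y_{\gamma,j},f_{\gamma,j},z_{\gamma,j}$. Then $Y_j\in P$ is an additive
polynomial over $\ff_p$, and $\log|Y_j|\geq c_0\phi(\xi)$. The algebra $P_2$ of
this chart is generated over $P$ by the $Y_j^{-1}$, $U_j$, and $Z_j$.

Since $P_2$ is \'etale over $P$, the substitution $x_1\mapsto x_1+\epsilon$
extends to the Taylor homomorphism $\Theta:P_2\ra\mathcal K[[\epsilon]]$, whose
coefficients are the Hasse derivatives. We have $\Theta Y_j=Y_j+L_j(\epsilon)$,
where $L_j\in\epsilon\ff_p[\epsilon]$ has degree at most a constant $d_0\geq1$.
Put $c=c_0/(2d_0)$ and $\rho=e^{c\phi(\xi)}$. Let $\|\cdot\|_\rho$ be the Gauss
norm of radius $\rho$. Then $\|L_j\|_\rho\leq|Y_j|^{1/2}$. Consequently the series
$\Theta(Y_j^{-1})$ and
$$
\Theta U_j=U_j(1+L_j/Y_j)^{1/N},\qquad
\Theta Z_j=Z_j-\sum_{i\geq0}(\Theta U_j-U_j)^{Q^i}
$$
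converge in this norm, because $\|\Theta U_j-U_j\|_\rho\leq|Y_j|^{-1/6}<1$. Thus
$\Theta$ takes values in the Tate algebra of radius $\rho$.

For $0<\rho'\leq\rho$, the function $f\mapsto\|\Theta f\|_{\rho'}$ is a
multiplicative seminorm on $P_2$. It agrees with $|\cdot|$ on
$k[Y_1^{\pm1},Y_2^{\pm1},Y_3^{\pm1}]$, since $|\cdot|$ is monomial there and
$\|\Theta Y_j/Y_j-1\|_{\rho'}<1$. Each $f\in P_2$ is integral over this Laurent
ring. By the Newton polygon of an integral equation, $\|\Theta f\|_{\rho'}$ can
take only finitely many values as $\rho'$ varies. It is continuous in $\rho'$ and
tends to $|f|$ as $\rho'\ra0$, so it is constantly equal to $|f|$. Hence
$|D_if|\leq\rho^{-i}|f|$ for $f\in P_2$ and all $i$.

The series $1+\sum_{i\geq1}c_i\epsilon^i$ with $|c_i|\leq\rho^{-i}$ form a
multiplicative group, so the estimate extends to fractions. These are dense in
$\mathcal K$. For $i\leq r$, the operator $D_i$ is $\mathcal K^q$-linear and hence
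continuous, so the estimate holds on $\mathcal K$.
\end{proof}

We can now combine these estimates with the obstruction of Section
\ref{obstruction}.

\begin{thm}\label{example} For every prime $p$ there is a three-dimensional
complete normal local domain $T$ of characteristic $p$, with finite residue field
and regular punctured spectrum, such that no local factor of
$T\widehat{\tensor}_{\ff_p}k$ has a small Cohen-Macaulay module for any
algebraically closed field $k$ of characteristic $p$.
\end{thm}
\begin{proof}
Let $T$ be a local factor of $T_{\ff_p}$. Suppose that some local factor of $T_k$
has a small Cohen-Macaulay module, of rank $r$. Choose $e$ as above, and take $n$
large. Let $V$ be a connected component of the punctured spectrum of $\fZ_n$ that
lies over this factor. Let $S$ be the corresponding local ring, and let
$Z\ra\Spec S$ be the normal projective model of Lemma \ref{contract}. The map
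from $V$ is a composite of two Galois covers of $p$-power degree. By Lemma
\ref{unip}(ii), $S$ also has a small Cohen-Macaulay module of rank $r$. By
Proposition \ref{quotient}, $F_*\cO_V/\cO_V$ is unipotent and $V$ has a
translation structure.

The functions $h_1,h_2,h_3$ of Lemma \ref{small} generate an invertible ideal on
$Z$ whose zero set is the boundary. They therefore form a system of parameters of
$S$, and they define a map from $Z$ to the blowup of the closed point of
$\Spec k[[h_1,h_2,h_3]]$. Let $v$ extend $\ord$. The center of $v$ on $Z$
dominates the exceptional plane of the blowup. It is therefore a boundary
divisor, and $v$ is the valuation of that divisor because $Z$ is normal. Since
$\min_iv(h_i)=1$, the value $v(f)$ is the level of $f$ divided by
$\varepsilon_n$. Lemma \ref{contracting} now gives
$$
v(D_if)\geq v(f)+c/\varepsilon_n\qquad(1\leq i\leq r).
$$
As $\varepsilon_n\ra0$, this implies (\ref{gain}) for large $n$, and Proposition
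\ref{obstr} gives a contradiction.
\end{proof}

\section{Finite Stages of $R^+$}
\label{applications}

Let $T$ be the ring of Theorem \ref{example}. By the Cohen-Gabber Theorem (see
\cite{KS}), $T$ is a module-finite, generically separable extension of a ring
$A_0=\ff_p[[u_1,u_2,u_3]]$. The theorem may then be restated as follows:
\begin{equation}\label{nomap}
\text{there is no $A_0$-algebra map } T\ra\Mat_n(k[[u_1,u_2,u_3]]),
\end{equation}
for any $n\geq1$ and any field $k$ of characteristic $p$. Indeed, we may enlarge
$k$ to its algebraic closure, and such a map then gives a small Cohen-Macaulay
module over a factor of $T\widehat\tensor k$.

\subsection{The Mixed Characteristic Case}

Choose a primitive element $w\in T$, with minimal polynomial $\Phi\in A_0[X]$.
Let $\delta$ be a nonzero multiple of the discriminant that lies in the maximal
ideal of $A_0$. Then $\delta\in(\Phi,\Phi')$, and $T$ is generated over $A_0$ by
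finitely many elements $H_j(w)/\delta$ with $H_j\in A_0[X]$. Lift $\delta$ to
$\tilde\delta\in\zz_p[[u_1,u_2,u_3]]$, and fix $\nu\geq\max(3,\deg\Phi)$. For a
perfect field $k$, put
$$
A_k=k[[u_1,u_2,u_3]],\qquad
A'_k=W(k)[[u_1,u_2,u_3]]/(p-\tilde\delta^{\nu}),
$$
and write $A_0'=A'_{\ff_p}$. The ring $A_k'$ is a three-dimensional regular local
ring of mixed characteristic, and $A'_k/(\tilde\delta^\nu)=A_k/(\delta^\nu)$.

\begin{prop}\label{mixed} There is a module-finite extension domain $T'$ of $A_0'$
that admits no $A_0'$-algebra map to $\Mat_n(A'_k)$, for any $n\geq1$ and any
perfect field $k$ of characteristic $p$.
\end{prop}
\begin{proof}
Choose $\widetilde\Phi,\widetilde H_j\in A_0'[X]$ that agree with $\Phi,H_j$
modulo $\delta^\nu$, with $\widetilde\Phi$ monic of the same degree. Since
$H_j(w)/\delta$ is integral over $A_0$, the $i$th coefficient of the
characteristic polynomial of $H_j$ on $A_0[X]/(\Phi)$ is divisible by $\delta^i$.
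As $i\leq\nu$, the same holds for the lifts. Let $w'$ be a root of
$\widetilde\Phi$ in $(A_0')^+$. The elements $\widetilde H_j(w')/\tilde\delta$ are
then integral over $A_0'$. Let $T'$ be generated by these elements and $w'$.

Suppose that $T'$ maps to $\Mat_n(A_k')$. Choose $\Psi_0\in\Mat_n(A_k)$ that
agrees with the image of $w'$ modulo $\delta^\nu$. Then
$$
\Phi(\Psi_0)\equiv0\pmod{\delta^\nu},\qquad H_j(\Psi_0)\equiv0\pmod\delta.
$$
The ring $B=\Mat_n(A_k)\cap A_k[1/\delta][\Psi_0]$ is commutative and finite over
$A_k$, and $\Phi(\Psi_0)\in\delta^\nu B$. Since $\delta\in(\Phi,\Phi')$ and
$\nu\geq2$, the element $\Phi'(\Psi_0)$ divides $\delta$ in $B$. Since
$\nu\geq3$, it follows that $\Phi(\Psi_0)\in\Phi'(\Psi_0)^2\delta B$. Newton's
method gives $\Psi\in B$ with $\Phi(\Psi)=0$ and
$\Psi\equiv\Psi_0\pmod{\delta B}$. The map $w\mapsto\Psi$ on
$T[1/\delta]=A_0[w][1/\delta]$ sends each $H_j(w)/\delta$ into $\Mat_n(A_k)$.
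This contradicts (\ref{nomap}).
\end{proof}

In particular, $T'$ is a three-dimensional complete local domain of mixed
characteristic without a small Cohen-Macaulay module.

\subsection{The General Case}

\begin{thm}\label{main} Let $R$ be a complete local domain whose residue field has
characteristic $p>0$. Every module-finite extension domain of $R$ has a small
Cohen-Macaulay module if and only if $\dim R\leq2$.
\end{thm}
\begin{proof}
A complete local domain of dimension at most two has a Cohen-Macaulay
normalization. Suppose that $d=\dim R\geq3$, and let $k_0$ be the residue field.

If $R$ has characteristic $p$, then it is module-finite over a subring
$A=k_0[[u_1,\ldots,u_d]]$. Extend the inclusion $A_0\subseteq A$ to a map
$T\ra R^+$, and let $S$ be generated by $R$ and the image of $T$. A small
Cohen-Macaulay $S$-module is free over $A$, and so gives an $A_0$-algebra map
$T\ra\Mat_n(A)$. Setting $u_4=\cdots=u_d=0$ contradicts (\ref{nomap}).

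If $R$ has mixed characteristic, then it is module-finite over a subring
$A=C[[v_2,\ldots,v_d]]$, where $C$ is a Cohen ring of $k_0$. Extend $p$ to a
system of parameters of $A_0'$. This makes $A_0'$, and hence $T'$, module-finite
over $B_0=\zz_p[[v_2,v_3]]$. Extend the inclusion $B_0\subseteq A$ to a map
$T'\ra R^+$, and let $S$ be generated by $R$ and the image of $T'$.

Suppose that $M$ is a small Cohen-Macaulay $S$-module. Let $k$ be an algebraic
closure of $k_0$. Choose a local map $C\ra W(k)$, and extend it to
$A\ra B=W(k)[[v_2,v_3]]$ by killing the remaining variables. Then $M\tensor_AB$
is a nonzero finite free $B$-module with an action of $T'\tensor_{B_0}B$. It has
depth three, so it is free over the regular ring $A_0'\tensor_{B_0}B=A_k'$. This
contradicts Proposition \ref{mixed}.
\end{proof}

Because (\ref{nomap}) allows any residue field, finite generation cannot be
recovered by passing to a larger Noetherian ring either.

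\begin{cor} Let $B$ be a Noetherian $T$-algebra, and let $M$ be a finitely
generated $B$-module. Then $M$ is not a big Cohen-Macaulay $T$-module.
\end{cor}
\begin{proof}
Otherwise $u_1,u_2,u_3$ is a regular sequence on $M$, and
$M\neq(u_1,u_2,u_3)M$. Replace $B$ by $B/\mathrm{Ann}\,M$, localize at a minimal
prime of $(u_1,u_2,u_3)B$, and complete. If $k$ is a coefficient field of the
resulting ring, then $M$ becomes a nonzero finite free module over
$k[[u_1,u_2,u_3]]$. This contradicts (\ref{nomap}).
\end{proof}

\subsection{The Graded Case}

Finally, we show that the bound on the dimension in the graded theorem of
Hartshorne, Peskine-Szpiro, and Hochster is sharp.

\begin{cor} Let $k$ be an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item There is a normal projective threefold over $k$ that carries no
Cohen-Macaulay coherent sheaf of full support.
\item There is a four-dimensional standard graded normal domain $R$ over $k$,
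with homogeneous maximal ideal $m$, such that $R_m$ has no small Cohen-Macaulay
module. In particular, $R$ has no graded one.
\end{enumerate}
\end{cor}
\begin{proof}
Let $T_0$ be a local factor of $T\widehat\tensor k$. It is a normal isolated
singularity, and so it is the completed local ring of a point $x$ on a variety
over $k$ \cite[Theorem 3.8]{Ar}. After compactifying and normalizing, we may take
this variety $X$ to be normal and projective. Theorem \ref{example} gives (i).

For (ii), let $R$ be the homogeneous coordinate ring of a projectively normal
embedding of $X$. A small Cohen-Macaulay $R_m$-module extends to a finitely
generated $R$-module of full support that is Cohen-Macaulay on a neighborhood of
$m$. This neighborhood contains a closed point, other than the vertex, on the
line over $x$. The completed local ring at that point is $T_0[[u]]$. Completing
the module there and reducing modulo $u$ gives a small Cohen-Macaulay
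$T_0$-module, a contradiction.
\end{proof}

\end{document}
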